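\documentclass[a4paper,12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\Z}{\mathcal Z}
\newcommand{\V}{\mathsf V}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Integral means and fractal eigenvectors of critical random matrices}
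\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Gaussian random matrices whose entries decay at the borderline rate
between localization and delocalization. For the ultrametric ensemble at its
critical point, with any coupling, we prove that eigenvectors are neither
localized nor ergodic. Up to an arbitrarily small fraction of their mass,
their weights lie between $N^{-1+\delta}$ and $N^{-\delta}$, and the limiting
spectral measures are purely singular continuous. For critical power-law
random band matrices, in every dimension and at every coupling, we prove the
upper bound on the weights and the absence of point spectrum. Both results
come from estimates on the average integral means of the resolvent. These are
obtained by mixing two trial functions, in a way that resembles the treatment of whole-plane SLE in
Ref.~\cite{BDZ}.
\end{abstract}
\maketitle

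\section{Introduction}

The eigenvectors of a disordered system are expected to be of three kinds.
Localized ones live on boundedly many sites, and ergodic ones fill a positive
fraction of the volume. At the transition between the two they should occupy a
fractal set, and the spectrum should be singular continuous. An account of
this picture can be found in the review by Evers and Mirlin \cite{EM}. We are
concerned here with the third kind.

The standard examples of criticality have long-range hopping. By counting
resonances, Levitov \cite{Levitov} argued that amplitudes of size $|x-y|^{-d}$
in dimension $d$ destroy localization, however weak they are. Mirlin,
Fyodorov, Dittes, Quezada and Seligman \cite{MFDQS} introduced the
\emph{power-law random band matrices}, and predicted that for $d=1$ this decay
produces critical eigenvectors at every coupling. Fyodorov, Ossipov and
Rodriguez \cite{FOR} made the same prediction for a hierarchical version, the
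\emph{ultrametric ensemble}.

Rigorous work has dealt with the two sides of the transition. Localization at
large disorder for faster decay goes back to Aizenman and Molchanov \cite{AM}.
The results closest to ours are those of von Soosten and Warzel on the
ultrametric ensemble. They proved localization when the decay is faster than
critical \cite{SW1}, and obtained delocalization results when it is slower
\cite{SW1,SW2}. The critical point is covered by neither paper, and to our
knowledge the nature of its eigenvectors has remained open.

In this article we show that the eigenvectors of the critical ultrametric
ensemble are indeed fractal, and we prove Levitov's prediction for the band
matrices. The statements are collected in Theorem \ref{thm:main}. No
perturbative assumption is made on the coupling.

The method has a parallel in the study of harmonic measure. Beliaev and Smirnov
\cite{BS} estimated the average integral means of the SLE map by turning an
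approximate solution of a differential equation into sub- and super-solutions,
through a slowly varying factor. Beliaev, Duplantier and Zinsmeister
\cite{BDZ} treated the case where this trial function fails in some region.
They added a second one, which takes over there and does no harm elsewhere. Our
argument resembles this construction, though it uses none of the theorems of these papers. The SLE
map corresponds to a diagonal entry of the resolvent, and harmonic measure to
the spectral measure. Our first trial function fails where the hyperbolic
derivative of the resolvent entry is close to $0$ or to $1$. The second one is
designed for these two regions, and the two are mixed in Section
\ref{sec:mix}.

Several other ideas should be credited. The link between the singularity of a
measure and the logarithmic gradient of its Poisson integral is classical; see
Gonz\'alez and Nicolau \cite{GN}. Lemma \ref{lem:WM} is a form of the Wegner
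and Minami estimates \cite{Wegner,Minami}, proved by rank-one perturbation as
in Ref.~\cite{CGK}. The way we use Gaussian integration by parts to exclude
concentration is familiar from Tanaka's formula and Malliavin calculus. A
different route to delocalization by resonances is due to Aizenman and Warzel
\cite{AW}. Finally, fractal eigenvectors are known rigorously in the
Rosenzweig--Porter model \cite{SW3,Benigni}, where all off-diagonal entries
have the same size.

\subsection{Definitions and Statements}
Let $\V$ be a set of $N$ sites. Let $H=(H_{xy})_{x,y\in\V}$ be a real
symmetric matrix whose entries are, up to symmetry, independent centered
Gaussian variables of variances $s_{xy}$. We fix $A\ge1$ and consider three
hypotheses.
\begin{itemize}
\item[(H1)] For every $x$, $s_{xx}\ge 1/A$ and $\sum_y s_{xy}\le A$.
\item[(H2)] For every $R\in[1,N]$ there is a partition of $\V$ into
\emph{blocks} $B$ with $R/A\le|B|\le R$, such that $s_{xy}\ge 1/(AR^2)$
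whenever $x$ and $y$ lie in the same block.
\item[(H3)] For these partitions, and with $B(x)$ the block of $x$,
\[
\max_{y\notin B(x)}s_{xy}\le A/R^2,\qquad \sum_{y\notin B(x)}s_{xy}\le A/R
\qquad\text{for all }x.
\]
\end{itemize}
Throughout, $C$ denotes a constant that depends only on $A$.

\begin{definition}\label{def:models}
The \emph{ultrametric ensemble} of exponent $\alpha$ has
$\V=\{0,\dots,2^n-1\}$ and $s_{xy}\asymp 2^{-2\alpha\,\mathrm d(x,y)}$, where
$\mathrm d(x,y)$ is the least $k$ such that $x$ and $y$ lie in one dyadic
interval of length $2^k$. The \emph{power-law random band matrix} of exponent
$\alpha$ has $\V=\{1,\dots,L\}^d$ and $s_{xy}\asymp(1+|x-y|)^{-2\alpha d}$,
with the Euclidean or the periodic distance. Both are called \emph{critical}
when $\alpha=1$.
\end{definition}

The constants implicit in $\asymp$ contain the coupling. They are arbitrary,
but independent of $N$. The critical ultrametric ensemble satisfies
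(H1)--(H3), with dyadic intervals as blocks. The critical band matrices
satisfy (H1) and (H2), with boxes of side comparable to $R^{1/d}$.

Let $\lambda_i$ and $v_i$ be the eigenvalues and orthonormal eigenvectors of
$H$. The spectral measure at $x$ is $\mu_x=\sum_i v_i(x)^2\delta_{\lambda_i}$.
We sample $H$, then a uniform index $i$, then a site $x$ with probability
\[
p:=v_i(x)^2,
\]
and we call the resulting law $\Q$. Equivalently, $x$ is uniform and
$\lambda_i$ is drawn from $\mu_x$. Localization corresponds to $p\asymp1$, and
ergodicity to $p\asymp1/N$. A \emph{limiting spectral measure} is any limit in
law of $\mu_x$, with $x$ uniform, along a sequence $N\to\infty$ with $A$
fixed. Such limits exist by (H1). If the matrices seen from $x$ converge in
law, in the strong resolvent sense, the limit is the spectral measure of the
infinite-volume operator.

\begin{theorem}\label{thm:main}
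Let $0<\delta<1$ and $\delta\log N\ge2$.

i) Under (H1) and (H2), hence for both critical ensembles,
\[
\Q\big(p\ge N^{-\delta}\big)\le C\delta^{1/40},
\]
and every limiting spectral measure is almost surely free of atoms.

ii) Under (H1)--(H3), hence for the critical ultrametric ensemble, we also
have
\[
\Q\big(p\le N^{-1+\delta}\big)\le C\delta^{1/40}+CN^{-\delta},
\]
and every limiting spectral measure is almost surely purely singular
continuous.
\end{theorem}

In case \emph{ii)}, take $\delta$ small and $N$ large. Then nearly all
eigenvectors carry nearly all their mass on at most $N^{1-\delta}$ sites, and
almost none of it on any set of $N^{\delta/2}$ sites. In particular, neither a
localized nor an ergodic phase can occupy a positive fraction of the spectrum.

\begin{remark}
We do not compute the fractal exponents, and the power $1/40$ is not meant to
be sharp. For the band matrices we prove Statement \emph{i)} only. What is
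missing for Statement \emph{ii)} is explained in Section \ref{sec:last}.
\end{remark}

Theorem \ref{thm:main} is deduced from a statement on integral means. For
$z=E+i\eta$ with $\eta>0$, put
\[
G=(H-z)^{-1},\qquad Y=\Im G_{xx},\qquad 0<\eta Y\le1 .
\]
For a function $f$ of $(H,x,z)$, its \emph{average integral mean} at height
$\eta$ is
\[
\av f=\frac1{\pi N}\sum_{x\in\V}\E\int_\R f\,dE .
\]
Thus $\av Y=1$. If $X$ is an independent standard Cauchy variable, then
\begin{equation}\label{eq:Q}
\av{Yf}=\Q\big[f(H,x,\lambda_i+\eta X+i\eta)\big].
\end{equation}

\begin{theorem}\label{thm:means}
Let $1/N\le\eta<1$ and $0<t\le1/2$.

i) Under (H1) and (H2),
$\ \av{Y(\eta Y)^t}\le C\,\big(t\log(1/\eta)\big)^{-1/40}$.

ii) Under (H1)--(H3),
$\ \av{Y(1+Y)^{-t}}\le C\,\big(t\log(1/\eta)\big)^{-1/40}$.
\end{theorem}

\section{Differential operators}\label{sec:op}

Two operators are involved. One acts on the spectral parameter and the other
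on the entries of $H$. We assume (H1) and (H2) from now on.

Let $\Gamma=\eta G$. This is a symmetric contraction with
$\Gamma^*\Gamma=\Im\Gamma$, and the eigenvalues of $\Im\Gamma$ are
\[
k_i=\frac{\eta^2}{(\lambda_i-E)^2+\eta^2}.
\]
With $e_x$ the coordinate vector at $x$, we set
\begin{equation}\label{eq:theta}
\phi=\sqrt\eta\,Ge_x,\qquad \|\phi\|^2=Y,\qquad
\theta=\frac{|\phi^T\phi|}{Y}=\frac{\eta\,|\partial_zG_{xx}|}{\Im G_{xx}}
\in[0,1].
\end{equation}
So $\theta$ is the hyperbolic derivative of the map $z\mapsto G_{xx}$. The
Laplacian $\Delta$ in $z$ satisfies
\begin{equation}\label{eq:lap}
\eta^2\Delta f(Y)=f''(Y)\,Y^2\theta^2 .
\end{equation}

For $B\subset\V$, let $P_B$ be the coordinate projection and
\begin{equation}\label{eq:T}
T_B=\|\Gamma P_B\|_{\HS}^2=\eta\sum_{y\in B}\Im G_{yy},
\qquad\text{so that}\qquad \sum_{x\in\V}\|P_B\phi\|^2=\frac{T_B}\eta .
\end{equation}

\begin{lemma}\label{lem:WM}
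For $x\ne y$, $B\subset\V$ and $j=1,2,3$,
\begin{align}
&\E\int\big(\Im G_{xx}\Im G_{yy}-(\Im G_{xy})^2\big)\,dE\le C,
\label{eq:minami}\\
&\E\int T_B^{\,j}\,dE\le C\eta|B|\,(1+\eta|B|)^{j-1}.\label{eq:Tmom}
\end{align}
\end{lemma}

\begin{proof}
We only use the bound $s_{xx}\ge1/A$, which passes to principal submatrices.
Let $G^{(x)}$ be the resolvent of $H$ with the site $x$ removed, extended by
zero. It does not depend on $H_{xx}$, and
$G^{(x)}e_y=Ge_y-(G_{xy}/G_{xx})Ge_x$. Since $\Im G$ is the Gram matrix of the
vectors $\sqrt\eta\,Ge_y$, the squared distance from $\sqrt\eta\,Ge_y$ to the
line $\C Ge_x$ is
\begin{equation}\label{eq:gram}
\Im G_{yy}-\frac{(\Im G_{xy})^2}{\Im G_{xx}}\le\Im G^{(x)}_{yy}.
\end{equation}
We have $G_{xx}=(H_{xx}-w)^{-1}$, where $\Im w>0$ and $w$ does not depend on
$H_{xx}$. As $H_{xx}$ has a bounded density, the average of $\Im G_{xx}$ over
$H_{xx}$ is at most $C$. Multiplying Eq.~\eqref{eq:gram} by $\Im G_{xx}$ and
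using $\int\Im G^{(x)}_{yy}dE=\pi$, we get \eqref{eq:minami}.

Next, $0\le\Im G\le1/\eta$ as a matrix, so
\begin{equation}\label{eq:ward}
\sum_y(\Im G_{xy})^2\le\Im G_{xx}/\eta .
\end{equation}
Summing Eq.~\eqref{eq:gram} over $y\in B$ therefore gives
$T_B\le T_B^{(x)}+1$, where $T_B^{(x)}$ is built from $G^{(x)}$. Hence
\[
T_B^{\,j+1}\le2^{j-1}\eta\sum_{x\in B}\Im G_{xx}\,\big((T_B^{(x)})^j+1\big),
\]
and
$\E\int T_B^{\,j+1}dE\le C\eta\sum_{x\in B}\big(\E\int(T_B^{(x)})^jdE+1\big)$.
Since $\int T_B\,dE=\pi\eta|B|$, Eq.~\eqref{eq:Tmom} follows by induction on
$j$.
\end{proof}

We now fix a parameter $K\ge1$. Until the end of the proof of Lemma
\ref{lem:mix} we assume that
\[
K/N\le\eta\le1,
\]
and we use the partition of (H2) with $R=K/\eta$. Sums over $B$ run over its
blocks. By Eqs.~\eqref{eq:T} and \eqref{eq:Tmom},
\begin{equation}\label{eq:Tav}
\Big\langle\sum_BT_B^{\,j}\|P_B\phi\|^2\Big\rangle
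=\frac1{\pi N\eta}\sum_B\E\int T_B^{\,j+1}dE\le CK^j,\qquad j=1,2.
\end{equation}

Let $a$ run over the unordered pairs $\{y,y'\}$ of sites lying in a common
block. Put $J_a=e_ye_{y'}^T+e_{y'}e_y^T$ if $y\ne y'$, and
$J_a=\sqrt2\,e_ye_y^T$ if $y=y'$. For complex vectors $u,w$, expanding the
square gives
\[
\sum_a|u^TJ_aw|^2=\sum_B\big(\|P_Bu\|^2\|P_Bw\|^2+|u^TP_B\bar w|^2\big).
\]
Applying this to the rows of a matrix $M$, we obtain
\begin{equation}\label{eq:J}
\sum_B\|MP_B\|_{\HS}^2\|P_Bw\|^2\ \le\ \sum_a\|MJ_aw\|^2\ \le\
2\sum_B\|MP_B\|_{\HS}^2\|P_Bw\|^2 .
\end{equation}

Write the block-diagonal part of $H$ as $\sigma\sum_ah_aJ_a$, with
$\sigma^2=1/(2AR^2)$. By (H2), the independent Gaussian variables $h_a$ have
variances $\varsigma_a^2\ge1$. With $D_a=\partial/\partial h_a$, our second
operator is the Ornstein--Uhlenbeck generator
\[
\N=\sum_a\big(D_a^2-\varsigma_a^{-2}h_aD_a\big).
\]
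For a $C^2$ function $f$ with bounded first and second derivatives,
\begin{equation}\label{eq:OU}
\E\,\N f=0,\qquad
\E|\N f|^2\le\E\sum_a|D_af|^2+\E\sum_{a,a'}|D_aD_{a'}f|^2 .
\end{equation}
The first relation is an integration by parts. For the second, expand $f$ in
Hermite polynomials. On the term of multi-degree $(n_a)$, it reduces to
$n_a\varsigma_a^{-4}\le n_a\varsigma_a^{-2}$. Finally,
\begin{equation}\label{eq:Dphi}
D_a\phi=-\gamma\,\Gamma J_a\phi,\qquad
\gamma:=\frac\sigma\eta=\frac1{\sqrt{2A}\,K}.
\end{equation}

\begin{lemma}\label{lem:N}
We have $\av{\sum_a\|D_a\phi\|^2}\le C$ and $\av{\|\N\phi\|^2}\le C$.
\end{lemma}

\begin{proof}
By Eq.~\eqref{eq:J},
$\sum_a\|D_a\phi\|^2\le2\gamma^2\sum_BT_B\|P_B\phi\|^2$. Its mean is at most
$C\gamma^2K\le C$ by Eq.~\eqref{eq:Tav}. Next,
$D_aD_{a'}\phi=\gamma^2(\Gamma J_a\Gamma J_{a'}+\Gamma J_{a'}\Gamma J_a)\phi$,
and two applications of Eq.~\eqref{eq:J} give
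\[
\sum_{a,a'}\|D_aD_{a'}\phi\|^2\le16\gamma^4\sum_{B,B'}
T_B\,\|P_B\Gamma P_{B'}\|_{\HS}^2\,\|P_{B'}\phi\|^2 .
\]
Summation over $x$ replaces the last factor by $T_{B'}/\eta$. The quantity
$\|P_B\Gamma P_{B'}\|^2_{\HS}$ is symmetric in $B,B'$, and its sum over $B'$
is $T_B$. Using $2T_BT_{B'}\le T_B^2+T_{B'}^2$, we bound the result by
$16\gamma^4\eta^{-1}\sum_BT_B^3$. The mean is thus at most
$C\gamma^4K^2\le C$, and Eq.~\eqref{eq:OU} concludes the proof.
\end{proof}

\section{Trial functions and their exceptional regions}\label{sec:trial}

The two parts of Theorem \ref{thm:means} are treated together. The superscript
$+$ refers to part \emph{i)}, and the superscript $-$ to part \emph{ii)}. We
set
\[
\eps=K^{-4},\qquad b=K^{-1/2}.
\]

\subsection{Power-law trial functions}
We multiply the harmonic function $Y$ by a slowly varying factor:
\[
\psi_0^+=Y(\eta Y)^t,\qquad \psi_0^-=Y(1+Y)^{-t},\qquad 0\le\psi_0^\pm\le Y .
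\]
Let $\D^+=\eta^2\Delta-2t\,\eta\partial_\eta$ and $\D^-=\eta^2\Delta$. From
Eq.~\eqref{eq:lap} we find, for all $\eta>0$,
\begin{align}
\D^+\psi_0^+&=-t(1+t)(1-\theta^2)\,\psi_0^+,\label{eq:Dplus}\\
\D^-\psi_0^-&=-t\,\theta^2\,\frac{Y\,(2+(1-t)Y)}{(1+Y)^2}\,\psi_0^-
\ \le\ -\frac t2\,\theta^2\,\frac Y{1+Y}\,\psi_0^-.\label{eq:Dminus}
\end{align}
Both functions are super-solutions. They lose strictness in the
\emph{exceptional regions}
\[
\Z^+=\{1-\theta^2\le\eps^2\},\qquad \Z^-=\{\theta\le\eps\}.
\]
One has $\theta=1$ for a single atom, and $\theta=0$ for Lebesgue measure. The
two regions thus correspond to the two behaviors that we wish to exclude.

\subsection{The second trial function}
Both regions are described by quadratic maps of $\phi$, namely
\[
q^+(\phi)=2\Re\phi\wedge\Im\phi\in\Lambda^2\R^N,\qquad
q^-(\phi)=\phi^T\phi\in\C .
\]
Here $|u\wedge w|^2=\|u\|^2\|w\|^2-(u\cdot w)^2$. One checks that
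$|q^+|^2+|q^-|^2=Y^2$, so that $\Z^\pm=\{|q^\pm|\le\eps Y\}$. The second trial
function will be a multiple of
\[
F^\pm=\big(|q^\pm(\phi)|^2+\eps^2\|\phi\|^4\big)^{1/2},
\]
which has a large curvature on $\Z^\pm$. Below, a prime denotes the real
differential at $\phi$.

\begin{lemma}\label{lem:F}
For either sign, $\av{\N F}=0$ and
\begin{equation}\label{eq:NF}
\N F\ \ge\ \frac{\one_{\Z}}{6\eps Y}\sum_a|q'(D_a\phi)|^2-\mathcal E,
\end{equation}
where $\mathcal E=3\|\phi\|\,\|\N\phi\|+5\sum_a\|D_a\phi\|^2$ satisfies
$\av{\mathcal E}\le C$.
\end{lemma}

\begin{proof}
We have $F=|\Phi|$ for the quadratic map $\Phi=(q,\eps\|\phi\|^2)$, which does
not vanish. Since $|\Phi(h)|\le\sqrt2\|h\|^2$, polarization gives
$|F'(h)|\le|\Phi'(h)|\le3\|\phi\|\|h\|$. The second derivative in the
direction $h$ is
\[
F''(h)=\frac{2\,\Phi\cdot\Phi(h)}{|\Phi|}
+\frac{|\Phi\wedge\Phi'(h)|^2}{|\Phi|^3}.
\]
The first term is at least $-3\|h\|^2$, and the second is nonnegative. On $\Z$
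we have $|\Phi|^3\le3\eps^3Y^3$. There, keeping only the components of the
wedge product that involve the last coordinate,
\[
|\Phi\wedge\Phi'(h)|\ge\eps\,\big|Yq'(h)-2\Re(\phi^*h)\,q\big|
\ge\eps Y\big(|q'(h)|-2\eps\|\phi\|\|h\|\big)_+ .
\]
As $(r-s)_+^2\ge r^2/2-s^2$ for $r,s\ge0$, it follows that
\[
F''(h)\ge\one_\Z\,\frac{|q'(h)|^2}{6\eps Y}-5\|h\|^2 .
\]
The chain rule $\N F=F'(\N\phi)+\sum_aF''(D_a\phi)$ now gives
Eq.~\eqref{eq:NF}. The bound on $\av{\mathcal E}$ follows from Lemma
\ref{lem:N} and the Cauchy--Schwarz inequality.

Lastly, $|F''(h)|\le C\eps^{-1}\|h\|^2$. So for fixed $z$ the function $F$ has
bounded derivatives in the $h_a$, and $\E\,\N F=0$. By Lemma \ref{lem:N} we
also have $\av{|\N F|}<\infty$, and Fubini's theorem gives $\av{\N F}=0$.
\end{proof}

\subsection{Auxiliary estimates}
To use Eq.~\eqref{eq:NF}, we must know that the sum in it is rarely small. Two
tail bounds are needed. For $c>0$, let
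$Y_c=\eta^{-1}\sum_iv_i(x)^2k_i\one_{k_i\le c}$. This is the part of $Y$ that
comes from distant eigenvalues. Under the law in Eq.~\eqref{eq:Q} we have
$k_i=1/(1+X^2)$, and $\Q[\lambda_i^2]\le A$ by (H1). Hence, for $E_0\ge1$,
\begin{equation}\label{eq:tails}
\av{Y_c}\le C\sqrt c,\qquad \av{Y\one_{|E|>E_0}}\le C/E_0 .
\end{equation}

The first lemma says that $\phi$ mostly lives on blocks that carry several
states near the energy $E$.

\begin{lemma}\label{lem:many}
Let $T_B'=\|(\Im\Gamma)P_B\|_{\HS}^2$ and
$\mathcal B=\sum_B\one_{T_B'\le2}\|P_B\phi\|^2$. Then
$\av{\mathcal B}\le CK^{-1/4}$.
\end{lemma}

\begin{proof}
We have $T_B=\sum_ik_i\|P_Bv_i\|^2$ and $T'_B=\sum_ik_i^2\|P_Bv_i\|^2$. The
inequality $k\le k^2/b+k\one_{k\le b}$ gives
\[
T_B\one_{T_B'\le2}\le\frac2b+\eta\sum_{x\in B}Y_b .
\]
We use this for $|E|\le E_0$, and $\mathcal B\le Y$ for $|E|>E_0$. There are
at most $AN\eta/K$ blocks, so Eqs.~\eqref{eq:T} and \eqref{eq:tails} yield
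\[
\av{\mathcal B}\le C\Big(\frac{E_0}{bK}+\sqrt b+\frac1{E_0}\Big).
\]
Take $E_0=K^{1/4}$.
\end{proof}

The second lemma says that $\phi$ is confined to the block of its source. It
is the only place where (H3) enters.

\begin{lemma}\label{lem:conf}
Assume (H3), and let $P^\perp=1-P_{B(x)}$. Then
\begin{equation}\label{eq:conf}
\av{\|P^\perp\phi\|^2}+\av{\|P^\perp\Gamma\phi\|^2}\le C/K .
\end{equation}
\end{lemma}

\begin{proof}
Write $y\nsim y'$ when $y$ and $y'$ lie in different blocks. For $j=1,2$,
\[
\av{\|P^\perp\Gamma^{j-1}\phi\|^2}
=\frac1{\pi N\eta}\int\sum_{x\nsim y}\E\,|(\Gamma^j)_{xy}|^2\,dE .
\]
Condition on the block-diagonal part of $H$. Conjugation by $1-2P_{B(x)}$
preserves the conditional law, and it changes the sign of $(\Gamma^j)_{xy}$
when $y\nsim x$. These entries therefore have conditional mean zero. By the
Gaussian Poincar\'e inequality,
\[
\sum_{x\nsim y}\E\,|(\Gamma^j)_{xy}|^2\le\sum_{y\nsim y'}s_{yy'}\,
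\E\,\|\partial_{yy'}\Gamma^j\|_{\HS}^2 ,
\]
where $\partial_{yy'}$ is the derivative in the variable $H_{yy'}=H_{y'y}$.
Now
$\partial_{yy'}\Gamma=-\eta^{-1}\Gamma(e_ye_{y'}^T+e_{y'}e_y^T)\Gamma$,
$\|\Gamma e_y\|^2=\eta\Im G_{yy}$ and $\|\Gamma\|\le1$. Thus
$\|\partial_{yy'}\Gamma^j\|_{\HS}^2\le16\Im G_{yy}\Im G_{y'y'}$. By
Eqs.~\eqref{eq:minami}, \eqref{eq:ward} and (H3),
\[
\sum_{y\nsim y'}s_{yy'}\,\E\int\Im G_{yy}\Im G_{y'y'}\,dE
\le C\,\frac NR+\frac A{R^2}\,\frac{\pi N}\eta .
\]
Dividing by $\pi N\eta$ and recalling that $R\eta=K\ge1$, we get
Eq.~\eqref{eq:conf}.
\end{proof}

\section{Mixing the two trial functions}\label{sec:mix}

We first show that the second trial function is strict exactly where the first
one is not, up to a remainder with a small integral mean. Hypothesis (H3) is
assumed whenever the sign is $-$.

\begin{lemma}\label{lem:second}
For either sign, there are a constant multiple $\psi_1$ of $F$ and a function
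$\mathcal R_1\ge0$ such that
\[
\N\psi_1\ge Y\one_\Z-\mathcal R_1,\qquad \av{\mathcal R_1}\le CK^{-1/4}.
\]
\end{lemma}

\begin{proof}
We bound from below the sum in Eq.~\eqref{eq:NF}, at a point of $\Z$.

\emph{Case 1: the sign $+$.} Multiplying $\phi$ by a unimodular constant
multiplies each vector $h=-\gamma\Gamma J_a\phi$ by the same constant, and it
changes neither $q^+$ nor $(q^+)'(h)$. We may thus assume that $\phi=u+iw$,
with $u,w$ real, $u\cdot w=0$ and $\|w\|\le\|u\|$. On $\Z^+$ we have
$2\|u\|\|w\|\le\eps Y$, so that
\[
Y/2\le\|u\|^2\le Y,\qquad \|w\|^2\le\eps^2Y/2 .
\]
Moreover,
\[
(q^+)'(h)=2u\wedge\Im h+2\Re h\wedge w,\qquad
\Im h=-\gamma\big((\Im\Gamma)J_au+(\Re\Gamma)J_aw\big).
\]
Let $\Pi$ be the projection onto the orthogonal complement of $u$. Then
\[
|(q^+)'(h)|\ge2\gamma\|u\|\,\|\Pi(\Im\Gamma)J_au\|
-2\gamma\|u\|\,\|\Gamma J_aw\|-2\|w\|\,\|h\| .
\]
Squaring and summing over $a$ gives
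\begin{equation}\label{eq:three}
\frac1Y\sum_a|(q^+)'(D_a\phi)|^2\ge
\gamma^2\,\mathrm I-8\gamma^2\,\mathrm{II}-4\eps^2\sum_a\|D_a\phi\|^2,
\end{equation}
where $\mathrm I=\sum_a\|\Pi(\Im\Gamma)J_au\|^2$ and
$\mathrm{II}=\sum_a\|\Gamma J_aw\|^2$.

Since $1-\Pi$ has rank one and $\|\Im\Gamma\|\le1$, we have
$\|\Pi(\Im\Gamma)P_B\|_{\HS}^2\ge(T'_B-1)_+$. So Eq.~\eqref{eq:J} gives
\[
\mathrm I\ge\sum_B\one_{T_B'>2}\|P_Bu\|^2\ge Y/2-\mathcal B .
\]
By Eq.~\eqref{eq:J} and the Cauchy--Schwarz inequality,
\[
\mathrm{II}\le2\sum_BT_B\|P_Bw\|^2\le2\eps\,\mathcal T,\qquad
\mathcal T:=\Big(Y\sum_BT_B^2\|P_B\phi\|^2\Big)^{1/2},
\]
and $\av{\mathcal T}\le CK$ by Eq.~\eqref{eq:Tav}. Inserting these bounds into
Eqs.~\eqref{eq:three} and \eqref{eq:NF}, we obtain, both on and off $\Z^+$,
\[
\N F^+\ge\frac{\gamma^2}{12\eps}\big(Y\one_{\Z^+}-2\mathcal B\big)-\mathcal E',
\qquad \mathcal E':=2\mathcal E+3\gamma^2\mathcal T,
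\]
with $\av{\mathcal E'}\le C$. Take $\psi_1=12\eps\gamma^{-2}F^+$ and
$\mathcal R_1=2\mathcal B+12\eps\gamma^{-2}\mathcal E'$. Since
$\eps\gamma^{-2}=2AK^{-2}$, the claim follows from Lemma \ref{lem:many}.

\emph{Case 2: the sign $-$.} Here
$(q^-)'(D_a\phi)=-2\gamma\,(\Gamma\phi)^TJ_a\phi$. With $P=P_{B(x)}$,
Eq.~\eqref{eq:J} gives
\[
\sum_a|(q^-)'(D_a\phi)|^2\ge4\gamma^2\|P\Gamma\phi\|^2\|P\phi\|^2 .
\]
This is at least $\gamma^2bY^2$ on the set
\[
\mathcal G=\big\{\|P\phi\|^2\ge Y/2,\ \ \|P\Gamma\phi\|^2\ge bY/2\big\}.
\]
Off $\mathcal G$, one of the following three inequalities holds:
\[
\|P^\perp\phi\|^2>Y/2,\qquad \|P^\perp\Gamma\phi\|^2>bY/2,\qquad
\|\Gamma\phi\|^2<bY .
\]
Since $\|\Gamma\phi\|^2=\eta^{-1}\sum_iv_i(x)^2k_i^2$, we have
$Y\le\|\Gamma\phi\|^2/(2b)+Y_{2b}$. The third inequality therefore implies
$Y\le2Y_{2b}$. By Lemma \ref{lem:conf} and Eq.~\eqref{eq:tails},
\[
\av{Y\one_{\mathcal G^c}}\le C\Big(\frac1K+\frac1{bK}+\sqrt b\Big)
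\le CK^{-1/4}.
\]
By Eq.~\eqref{eq:NF},
\[
\N F^-\ge\frac{\gamma^2b}{6\eps}\,Y\big(\one_{\Z^-}-\one_{\mathcal G^c}\big)
-\mathcal E .
\]
Take $\psi_1=6\eps\gamma^{-2}b^{-1}F^-$ and
$\mathcal R_1=Y\one_{\mathcal G^c}+6\eps\gamma^{-2}b^{-1}\mathcal E$. Since
$\eps\gamma^{-2}b^{-1}=2AK^{-3/2}$, the claim follows.
\end{proof}

\begin{lemma}\label{lem:mix}
Let $m=tK^{-9}/4$. For either sign, there is a function $\mathcal R$ such that
\begin{equation}\label{eq:mix}
\D\psi_0-m\,\N\psi_1\le-m\,(\psi_0-\mathcal R),\qquad
\av{\mathcal R}\le CK^{-1/4}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\mathcal R=\mathcal R_1+Y\one_{Y\le1/K}$. By Eq.~\eqref{eq:tails} with
$E_0=K^{1/2}$,
\[
\av{Y\one_{Y\le1/K}}\le\frac{2E_0}{\pi K}+\frac C{E_0}\le CK^{-1/2},
\]
which gives the bound on $\av{\mathcal R}$. Recall that $\D\psi_0\le0$ and
$\N\psi_1\ge-\mathcal R_1$ everywhere, and that $\psi_0\le Y$.

\emph{Case 1: outside $\Z$, with $Y>1/K$.} Here $Y/(1+Y)\ge1/(2K)$ and
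$\eps^2=K^{-8}$. Eqs.~\eqref{eq:Dplus} and \eqref{eq:Dminus} give
$\D\psi_0\le-m\psi_0$, so the first trial function suffices.

\emph{Case 2: inside $\Z$.} Lemma \ref{lem:second} gives
$\N\psi_1\ge\psi_0-\mathcal R_1$, so the second one suffices.

\emph{Case 3: $Y\le1/K$.} Here $\psi_0\le\mathcal R-\mathcal R_1$, and the
inequality is immediate.
\end{proof}

It remains to take integral means and to apply a comparison argument in one
variable.

\begin{proof}[Proof of Theorem \ref{thm:means}]
For $\tau\in\R$, let $I(\tau)=\av{\psi_0}\in[0,1]$ at height $\eta=e^{-\tau}$.
The Poisson representation of $Y$ gives
$\eta|\nabla Y|+\eta^2|\nabla^2Y|\le CY$. Hence the same bound $CY$ holds for
$\eta|\nabla\psi_0|+\eta^2|\nabla^2\psi_0|$. We may therefore differentiate
under the integral, and we have $|I'|\le C$ and
$\av{\partial_E^2\psi_0}=0$. Consequently
\[
\av{\D\psi_0}=I''+\kappa I',\qquad \kappa^+=1+2t,\quad \kappa^-=1 .
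\]
Since $\D\psi_0\le0$ for all $\eta>0$, the function $e^{\kappa\tau}I'$ is
nonincreasing. It tends to $0$ as $\tau\to-\infty$, so $I$ is nonincreasing.

By Lemma \ref{lem:F}, the term $\N\psi_1$ disappears from the mean of
Eq.~\eqref{eq:mix}. We get
\[
I''+\kappa I'\le-m\,\big(I-CK^{-1/4}\big),\qquad 0\le\tau\le\log(N/K).
\]
Integrate over $[0,\tau_1]$. The integral of the left-hand side is bounded in
absolute value by $C$, and $I$ is nonincreasing. Thus
\begin{equation}\label{eq:final}
I(\tau_1)\le CK^{-1/4}+\frac{CK^9}{t\tau_1},\qquad 0<\tau_1\le\log(N/K).
\end{equation}

Now let $0<\tau\le\log N$. If $t\tau<1$ there is nothing to prove. Otherwise,
take $K=(t\tau)^{1/10}$ and $\tau_1=\tau/2$. This choice is allowed because
$K\le e^{\tau/2}$. Eq.~\eqref{eq:final} then gives
$I(\tau)\le I(\tau_1)\le C(t\tau)^{-1/40}$.
\end{proof}

\section{The critical phase}

\subsection{Eigenvectors and spectral measures}
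In this section we deduce Theorem \ref{thm:main}. We write
$Y_*=Y(\lambda_i+i\eta)$, a random variable under $\Q$. The explicit form of
the Poisson kernel shows that
\begin{equation}\label{eq:harnack}
Y_*/3\le Y(\lambda_i+\eta X+i\eta)\le3Y_*\qquad\text{if }|X|\le1 .
\end{equation}
The event $|X|\le1$ has probability $1/2$ and is independent of $(H,x,i)$.

\begin{proposition}\label{pr:loc}
Let $1/N\le\eta<1$ and $\delta\log(1/\eta)\ge2$. Then
$\Q(\eta Y_*\ge\eta^\delta)\le C\delta^{1/40}$. Under (H3), we also have
$\Q(Y_*\le\eta^{-\delta})\le C\delta^{1/40}$.
\end{proposition}

\begin{proof}
Take $t=1/(\delta\log(1/\eta))$, and evaluate $Y$ at
$\lambda_i+\eta X+i\eta$ with $|X|\le1$. By Eq.~\eqref{eq:harnack}, we have
$(\eta Y)^t\ge1/(2e)$ on the first event, and $(1+Y)^{-t}\ge1/(2e)$ on the
second. Apply Eq.~\eqref{eq:Q} and Theorem \ref{thm:means}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
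\emph{Eigenvectors.} Take $\eta=1/N$. Since $\eta Y_*\ge p$, the bound in
Statement \emph{i)} follows from Proposition \ref{pr:loc}.

For Statement \emph{ii)} we need a comparison in the other direction. Given
$H$, the triple $(x,i,E)$ with $E=\lambda_i+\eta X$ has density
$p\,k_i/(\pi N\eta)$. We also have $\sum_ik_i=T_\V$ and $\sum_xY=T_\V/\eta$.
Hence, for $c>0$, Eqs.~\eqref{eq:harnack} and \eqref{eq:Tmom} give
\[
\Q(p\le c\,\eta Y_*)\le2\,\Q\big(p\le3c\,\eta Y(E+i\eta)\big)
\le\frac{6c}{\pi N\eta}\,\E\int T_\V^2\,dE\le Cc .
\]
If $p\le N^{-1+\delta}$, then either $Y_*\le N^{2\delta}$ or
$p\le N^{-\delta}\eta Y_*$. These events have probabilities at most
$C\delta^{1/40}$ and $CN^{-\delta}$, respectively.

\emph{Spectral measures.} Let $\mu$ be a limiting spectral measure, and now
let $Y(z)=\Im\int(\lambda-z)^{-1}\mu(d\lambda)$. By Skorokhod's representation
and Fatou's lemma, the bounds of Theorem \ref{thm:means} hold for $\mu$, for
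every $\eta\in(0,1)$. So does Proposition \ref{pr:loc}, with $\lambda_i$
replaced by a point $\lambda$ drawn from $\mu$. Put
\[
d_\eta(\lambda)=\frac{\log\big(\eta Y(\lambda+i\eta)\big)}{\log\eta}.
\]
For small $\eta$, the event $d_\eta\le\delta$ has probability at most
$C\delta^{1/40}$. Under (H3), the same holds for the event
$d_\eta\ge1-\delta$. Apply Fatou's lemma as $\eta\to0$, and then let
$\delta\to0$. Almost surely, for $\mu$-almost every $\lambda$,
\[
\limsup_{\eta\to0}d_\eta(\lambda)>0,\qquad\text{and under (H3)}\quad
\liminf_{\eta\to0}d_\eta(\lambda)<1 .
\]
At an atom of $\mu$ we have $d_\eta\to0$. At almost every point for the
absolutely continuous part, $Y(\lambda+i\eta)$ has a finite positive limit, so
$d_\eta\to1$. The first possibility is therefore excluded, and under (H3) so
is the second.
\end{proof}

\subsection{Fractal dimensions and the transition}\label{sec:last}
Criticality is often stated in terms of the \emph{information dimension}
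\[
D_1(N)=-\frac1{N\log N}\,\E\sum_{i,x}v_i(x)^2\log v_i(x)^2
=\frac{\Q[\log(1/p)]}{\log N}.
\]

\begin{proposition}
There is $c=c(A)>0$ such that $D_1(N)\ge c$ for large $N$ under (H1) and (H2),
and $c\le D_1(N)\le1-c$ for large $N$ under (H1)--(H3).
\end{proposition}

\begin{proof}
Choose $\delta$ so that the bounds of Theorem \ref{thm:main} are at most $1/2$
for large $N$. Statement \emph{i)} gives $D_1\ge\delta/2$. For the upper
bound, note that
\[
\log\frac1{Np}\le\frac1{Np}-\delta\log N\,\one_{p>N^{-1+\delta}},
\qquad \Q\Big[\frac1{Np}\Big]\le1 .
\]
Statement \emph{ii)} then gives $D_1\le1-\delta/2+1/\log N$.
\end{proof}

For the ultrametric ensemble with $\alpha>1/2$, Hypothesis (H2) holds
uniformly in $N$ exactly when $\alpha\le1$. With dyadic blocks, (H3) holds
exactly when $\alpha\ge1$. The two halves of Theorem \ref{thm:main} thus
overlap only at $\alpha=1$, the point that separates the regimes studied in
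Refs.~\cite{SW1,SW2}.

We end with a comment, which is not used above. For the critical band
matrices, neighboring sites may lie in different blocks, and (H3) fails. Since
(H3) serves only to prove Eq.~\eqref{eq:conf}, Statement \emph{ii)} would
extend to them if that estimate were known. It says, roughly, that a wave
packet does not travel much farther than $1/\eta$ in time $1/\eta$. This is
expected in dimension one \cite{MFDQS}, but we have not proved it.

\end{document}
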